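\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage[left=2.5cm,right=2.2cm,top=2.5cm,bottom=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\title[Colliot-Th\'el\`ene--Panin conjecture on parabolic subgroups]{Colliot-Th\'el\`ene--Panin conjecture on parabolic subgroups outside small residue characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AffSp}{\mathbb A}
\newcommand{\ProjSp}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
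\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
A conjecture attributed to Colliot-Th\'el\`ene and Panin predicts that a reductive group over a regular local ring has a parabolic subgroup of every type that occurs in its generic fiber. We prove it for all reductive groups over all semilocal regular domains, ramified or not, in which $2$, $3$ and $5$ are invertible. For classical groups it is enough to invert $2$. The main new tool is a Springer-type theorem for flag schemes over an arbitrary noetherian semilocal ring.
\end{abstract}

\maketitle

\section{Introduction}

Panin and Gaidai-Turlov \cite{PGT} showed that a rationally isotropic nondegenerate quadratic form is isotropic over any semilocal regular domain that is geometrically regular over a dvr with $2$ invertible. Tursunbaev \cite{Tur} then removed the assumption of geometric regularity. Here we pass from quadratic forms to arbitrary reductive groups, again with no assumption on ramification. The statement in question is the following extension of Colliot-Th\'el\`ene's conjecture \cite{CT}; see \cite{Ces} and \cite[\S 1]{PGT}, where it is formulated for local rings. Our main result is Theorem~\ref{main}.

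\begin{conjecture}[Colliot-Th\'el\`ene, Panin]\label{conj}
Let $\OO$ be a semilocal regular domain with fraction field $K$, and let $G$ be a reductive $\OO$-group scheme. For every parabolic subgroup of $G_K$ there is a parabolic subgroup of $G$ of the same type.
\end{conjecture}

We attach to $G$ a set of primes $\Sigma(G)\subset\{2,3,5\}$. Write the adjoint group of $G_K$ as $\prod_i\Res_{K_i/K}G_i$ with $G_i$ absolutely simple. Then $\Sigma(G)$ is the union of the following sets.
\[
\begin{array}{l|c}
\text{type of } G_i & \text{primes}\\ \hline
\text{inner } A_n & \varnothing\\
\text{outer } A_n,\ B_n,\ C_n,\ \text{nontrialitarian } D_n,\ G_2 & \{2\}\\
\text{trialitarian } D_4,\ F_4,\ E_6,\ E_7 & \{2,3\}\\
E_8 & \{2,3,5\}
\end{array}
\]

\begin{theorem}\label{main}
Let $\OO$ be a semilocal regular domain and let $G$ be a reductive $\OO$-group scheme. If the primes of $\Sigma(G)$ are invertible in $\OO$, then Conjecture~\ref{conj} holds for $G$.
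\end{theorem}

Thus the conjecture is true for every reductive group over every regular local ring whose residue characteristic is not $2$, $3$ or $5$. We record two consequences. For $\mathcal A=\OO$ and $\varepsilon=1$ the first one is the theorem on quadratic forms of \cite{PGT, Tur}.

\begin{corollary}\label{hermitian}
Let $\OO$ be a semilocal regular domain with $2\in\OO^\times$. Let $(\mathcal A,\sigma)$ be an Azumaya algebra with involution over $\OO$, of the first or of the second kind, and let $(V,h)$ be a nondegenerate $\varepsilon$-hermitian space over it. For every totally isotropic submodule $N\subset V_K$ there is a totally isotropic direct summand of $V$ whose generic fiber is isomorphic to $N$. In particular, if $h$ is rationally isotropic, then it is isotropic.
\end{corollary}
\begin{proof}
Let $G$ be the identity component of the unitary group of $h$, so that $\Sigma(G)\subset\{2\}$. The scheme of totally isotropic direct summands of $V$ is smooth and projective over $\OO$. Its Stein factorization is finite \'etale, so $N$ determines a section of that factorization. The preimage of this section is the scheme of parabolic subgroups of $G$ of one type, and Theorem~\ref{main} gives it an $\OO$-point.
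\end{proof}

\begin{corollary}\label{quasi-split}
Under the assumptions of Theorem~\ref{main}, suppose that $G_K$ is quasi-split. Then $G$ has a Borel subgroup, and every rationally trivial $G$-torsor over $\OO$ is trivial. This applies to the split group of type $E_8$ whenever $30\in\OO^\times$.
\end{corollary}
\begin{proof}
Theorem~\ref{main} gives a Borel subgroup $B\subset G$. Let $T\subset B$ be a maximal torus, and let $E$ be a rationally trivial $G$-torsor. The twist of $G$ by $E$ has generic fiber $G_K$, so it has a Borel subgroup too. Hence $E$ is induced from a $B$-torsor, and then from a $T$-torsor \cite[Exp.~XXVI, 2.3]{SGA3}. These torsors are rationally trivial because $G(K)$ acts transitively on $(G/B)(K)$. The $T$-torsor is therefore trivial by \cite[Theorem~4.1]{CTS87}.
\end{proof}

In small dimension no prime has to be inverted.

\begin{theorem}\label{dim-three}
Conjecture~\ref{conj} holds for all $G$ if $\OO$ is excellent of dimension at most three.
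\end{theorem}

\begin{remark}
We do not prove Conjecture~\ref{conj} in full. Apart from Theorem~\ref{dim-three}, residue characteristics in $\Sigma(G)$ are not covered. Remark~\ref{remaining} shows that, for local rings, these cases follow from a weak form of resolution of singularities.
\end{remark}

For quadratic forms over rings containing a field, the problem was studied by Panin \cite{Pan} and by Panin and Pimenov \cite{PP}. For other groups, the case of Borel subgroups over unramified rings is treated in \cite[Theorem~9.5]{Ces} and \cite[\S 1]{Liu}, inner type $A_n$ is the subject of \cite{Oja}, and many exceptional homogeneous schemes in equal characteristic are handled in \cite{PPe}.

The proofs in \cite{Pan, PP, PGT, Tur} first produce a point of the quadric over a finite algebra of odd degree. They then descend this point by a semilocal form of Springer's theorem, such as \cite{GN}. For general groups the second step breaks down even over a field: Parimala \cite{Par} found a projective homogeneous variety that has a zero-cycle of degree one and no rational point. We show that, for flag schemes, every failure of descent is already caused by a residue field.

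\begin{theorem}\label{springer}
Let $A$ be a noetherian semilocal ring, let $G$ be a reductive $A$-group scheme, and let $Y$ be the scheme of parabolic subgroups of $G$ of a given type. Assume that
\begin{enumerate}
\item $Y$ has a point over the residue field of every prime ideal of $A$;
\item $Y$ has points over finite \'etale $A$-algebras of constant ranks $m_1,\dots,m_r$, where $\gcd(m_1,\dots,m_r)=1$.
\end{enumerate}
Then $Y(A)\neq\varnothing$.
\end{theorem}

Over a regular domain, condition (1) is automatic once $Y$ has a rational point. We verify a variant of condition (2) one prime at a time. Primes outside $\Sigma(G)$ are dealt with by Grothendieck's torsion index. For primes in $\Sigma(G)$ we use Gabber's alterations and geometric Lemma~\ref{geom-lemma}. This last step follows Tursunbaev \cite{Tur}, who carried it out for the prime $2$ by developing a construction of Panin and Pimenov \cite{PP}. The passage from local to semilocal rings that are not essentially of finite type over $\ZZ$ also uses a lemma of \cite{Tur}.

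\medskip

We use the following notation. Rings are commutative, apart from Azumaya algebras. The letter $\OO$ denotes a semilocal regular domain and $K$ its fraction field. A \emph{flag scheme}, or a flag scheme of $G$, over a ring $A$ is the scheme $\Par_t(G)$ of parabolic subgroups of a fixed type $t$ in a reductive $A$-group scheme $G$. It is smooth and projective, with geometrically connected fibers \cite[Exp.~XXVI, \S 3]{SGA3}. Types are sections of a finite \'etale scheme. So over a normal domain every type of the generic fiber extends uniquely, and Conjecture~\ref{conj} says that $Y(K)\neq\varnothing$ implies $Y(\OO)\neq\varnothing$ for flag schemes $Y$. A fiber over a closed point of the base is called a closed fiber.

\section{Reduction to the case of an absolutely simple group}

\begin{lemma}\label{simple-reduction}
It suffices to prove Theorem~\ref{main} for absolutely simple adjoint groups.
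\end{lemma}
\begin{proof}
Passing to the adjoint group does not change the flag schemes. An adjoint group has the form $\prod_i\Res_{\OO_i/\OO}G_i$, where the $G_i$ are absolutely simple and the $\OO_i$ are connected finite \'etale $\OO$-algebras \cite[Exp.~XXIV, 5.10]{SGA3}. Each $\OO_i$ is a semilocal regular domain, and $\Sigma(G_i)\subset\Sigma(G)$. The flag schemes of the product are the schemes $\prod_i\Res_{\OO_i/\OO}Y_i$, where $Y_i$ is a flag scheme of $G_i$.
\end{proof}

Inner forms of type $A_n$ yield to a known argument; compare \cite[\S 6]{AW}.

\begin{lemma}\label{type-A}
Conjecture~\ref{conj} holds for $G=\PGL_1(\mathcal A)$, where $\mathcal A$ is an Azumaya $\OO$-algebra.
\end{lemma}
\begin{proof}
By \cite{DeM}, we have $\mathcal A\cong M_r(\mathcal D)$ for an Azumaya algebra $\mathcal D$ over which all finitely generated projective modules are free. Since $\mathcal D$ is separable over the regular ring $\OO$, every finitely generated $\mathcal D$-module has a finite free resolution. After localization the same holds over $\mathcal D_K$. Thus the $K$-dimension of a simple $\mathcal D_K$-module is divisible by $\dim_K\mathcal D_K$, so $\mathcal D_K$ is a division algebra. Every parabolic subgroup of $\PGL_r(\mathcal D_K)$ is then conjugate to a block triangular one, and those are defined over $\OO$.
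\end{proof}

\section{Auxiliary results}

Let $A$ be a noetherian semilocal ring and let $T$ be a finite set of variables. We write $A(T)$ for the localization of $A[T]$ at the polynomials whose coefficients generate the unit ideal. This ring is semilocal, and its maximal ideals are the $\mm A(T)$ with $\mm\subset A$ maximal. Their residue fields are $(A/\mm)(T)$. The construction is functorial in $A$ and commutes with finite base change. Also, $A(T)(T')=A(T,T')$.

\begin{definition}\label{index}
For an $A$-scheme $Y$, let $I(Y/A)\subset\ZZ$ be the ideal generated by the ranks of the finite \'etale $A(T)$-algebras $B$ of constant rank with $Y(B)\neq\varnothing$. Here $T$ runs over all finite sets of variables.
\end{definition}

Let $A\to A'$ be a homomorphism of noetherian semilocal rings. Then
\begin{equation}\label{base-change}
I(Y/A)\subset I(Y_{A'}/A'),
\end{equation}
with equality for $A'=A(T)$. If $A'$ is finite \'etale of constant rank $e$ over $A$, then also
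\begin{equation}\label{transfer}
e\cdot I(Y_{A'}/A')\subset I(Y/A).
\end{equation}

\begin{construction}\label{generic-section}
Let $W\subset\ProjSp^w_A$ be a closed subscheme and let $c\geqslant 0$. Take variables $T=(T_{ij})$ with $1\leqslant i\leqslant c$ and $0\leqslant j\leqslant w$. The \emph{generic section of codimension $c$} is the subscheme $X\subset W_{A(T)}$ given by the equations $\sum_jT_{ij}x_j=0$. It has the following properties.
\begin{enumerate}
\item The immersion $X\subset W_{A(T)}$ is regular of codimension $c$. Indeed, over $A[T]$ the equations define a subbundle of corank $c$ in a trivial vector bundle on $W$.
\item Let $k$ be a residue field of $A$ and let $V\subset W_k$ be locally closed. Then $X\cap V_{k(T)}$ has dimension at most $\dim V-c$, and is empty if this number is negative. By Bertini's theorem, it is smooth if $V$ is smooth.
\item Suppose that the closed fibers of $X$ lie in an open subscheme of $W$ that is smooth of relative dimension $c$ over $A$. Then $X$ is finite \'etale over $A(T)$. Indeed, by (2) and the Jacobian criterion, $X$ is \'etale along its closed fibers, and it is proper.
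\end{enumerate}
The same holds if the $c$ equations are taken from different projective embeddings of $W$.
\end{construction}

\begin{lemma}\label{intersection}
Let $A$ be a noetherian semilocal domain. Let $W$ be a smooth projective $A$-scheme of constant relative dimension $c$ with an $A$-morphism $W\to Y$. For any line bundles $L_1,\dots,L_c$ on $W$, the fiberwise intersection number $(L_1\cdots L_c)$ lies in $I(Y/A)$.
\end{lemma}
\begin{proof}
By multilinearity we may assume that the $L_i$ are very ample. The corresponding generic section is finite \'etale of rank $(L_1\cdots L_c)$, and it maps to $Y$.
\end{proof}

\begin{lemma}\label{torsion-primes}
Let $G$ be an absolutely simple adjoint $\OO$-group scheme, and let $Y$ be a flag scheme of $G$ with $Y(K)\neq\varnothing$. Then $I(Y/\OO)$ contains a positive integer all of whose prime divisors lie in $\Sigma(G)$.
\end{lemma}
\begin{proof}
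Let $\OO'$ be the minimal connected Galois cover of $\OO$ over which $G$ becomes an inner form of the split group $G_0$. Its degree $e$ divides $6$, and the prime divisors of $e$ lie in $\Sigma(G)$. In type $A_n$, Lemma~\ref{type-A} gives $Y(\OO')\neq\varnothing$, so $e\in I(Y/\OO)$.

In the other types, $G_{\OO'}$ is the twist of $G_0$ by a $G_0$-torsor $E$. Let $T_0\subset B_0\subset G_0$ be a split maximal torus and a Borel subgroup. The scheme $E/B_0$ of Borel subgroups of $G_{\OO'}$ maps to $Y$, and each character of $T_0$ defines a line bundle on it. The top intersection numbers of these line bundles can be computed on a geometric fiber $G_0/B_0$. Their greatest common divisor is the torsion index $\tau$ of $G_0$ \cite{Gro}. The prime divisors of $\tau$ are the torsion primes of $G_0$ \cite{Dem}. For an adjoint group these are $2$ in types $B_n$, $C_n$, $D_n$, $G_2$; $2$ and $3$ in types $F_4$, $E_6$, $E_7$; and $2$, $3$, $5$ in type $E_8$. By Lemma~\ref{intersection} and \eqref{transfer}, we have $e\tau\in I(Y/\OO)$.
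\end{proof}

\begin{lemma}\label{residue-points}
A proper $\OO$-scheme with a $K$-point has a point over the residue field of every prime ideal $\pp\subset\OO$.
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_n$ be a regular system of parameters of $\OO_\pp$. For $i=1,\dots,n$ in turn, apply the valuative criterion to the dvr obtained by localizing $\OO_\pp/(x_1,\dots,x_{i-1})$ at the prime $(x_i)$.
\end{proof}

\begin{lemma}\label{multisection}
Let $A$ be a noetherian semilocal ring and let $f$ lie in its Jacobson radical. Let $Y$ be a flag scheme over $A$ with $Y(A/f)\neq\varnothing$. Then there is a finite flat $A$-algebra $C$ such that $Y(C)\neq\varnothing$ and $C/f\cong A/f\times C'$ for some $A/f$-algebra $C'$.
\end{lemma}
\begin{proof}
We may assume that $\spec A$ is connected. Let $d$ be the relative dimension of $Y$. Fix a closed immersion $\spec A/f\to Y$ over $A$, and let $\mathcal I$ be its ideal sheaf. Its image meets the fiber over a maximal ideal $\mm$ in a single reduced rational point $y_\mm$.

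We construct sections $s_j\in H^0(Y,\mathcal I(e_j))$ for $j=1,\dots,d$. We require that, in every closed fiber, the zero scheme of $s_1,\dots,s_j$ have pure dimension $d-j$ and be smooth at $y_\mm$. Suppose that $s_1,\dots,s_{j-1}$ are given. In each closed fiber, pick a closed point different from $y_\mm$ on every irreducible component of their zero scheme. For $e_j\gg0$, Serre vanishing lets us prescribe the values of $s_j$ in the fibers of $\mathcal I(e_j)$ at these points and at the $y_\mm$. We make $s_j$ nonzero at the picked points. The fiber of $\mathcal I$ at $y_\mm$ surjects onto the cotangent space of the closed fiber of $Y$. So we can also make the differential of $s_j$ at $y_\mm$ independent of the previous ones.

The zero scheme of $s_1,\dots,s_d$ is proper with finite closed fibers, so it equals $\spec C$ for a finite $A$-algebra $C$. The $s_j$ form a regular sequence in each closed fiber, so $C$ is flat. It is \'etale at the points $y_\mm$. The section $\spec A/f\to\spec C/f$ therefore lands in the \'etale locus and is an open and closed immersion.
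\end{proof}

\section{Springer-type theorem}

In this section $A$ is a noetherian semilocal ring, $G$ is a reductive $A$-group scheme, and $Y$ is a flag scheme of $G$. The group $G$ acts on $Y$ by conjugation, and we write $gP$ for $gPg^{-1}$. Let $B$ be an $A$-algebra and let $P\in Y(B)$, with unipotent radical $U_P$. We need three facts from \cite[Exp.~XXVI]{SGA3}.
\begin{itemize}
\item There is a parabolic subgroup $P^-$ opposite to $P$, and any two such subgroups are conjugate under $U_P(B)$ (1.8, 2.3, 4.3.2).
\item As a $B$-scheme, $U_P$ is isomorphic to a vector bundle (2.5).
\item If $B$ is semilocal, then $Y(B)=U_P(B)\,U_{P^-}(B)\cdot P$ (5.1).
\end{itemize}

\begin{definition}
Let $E_P(B)\subset G(B)$ be the subgroup generated by $U_P(B)$ and $U_{P^-}(B)$. It does not depend on the choice of $P^-$. For $P,Q\in Y(B)$ we write $P\sim Q$ if $Q=gP$ for some $g\in E_P(B)$.
\end{definition}

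If $Q=gP$ with $g\in E_P(B)$, then $E_Q(B)=gE_P(B)g^{-1}=E_P(B)$. Hence $\sim$ is an equivalence relation. It is preserved by base change, and it is compatible with finite products and filtered direct limits of rings. Over a semilocal ring, any two points of $Y$ are equivalent.

The next lemma uses the dilation technique of Quillen \cite{Qui} and Suslin \cite{Sus}. For elementary subgroups of isotropic reductive groups this technique was developed in \cite{PS}.

\begin{lemma}\label{patching}
Let $B\to B'$ be a flat homomorphism of $A$-algebras, and let $h\in B$ be such that $B/h\to B'/h$ is an isomorphism. Suppose that $P\in Y(B_h)$ and $Q\in Y(B')$ are equivalent over $B'_h$. Then there is $P'\in Y(B)$ with $P'\sim P$ over $B_h$.
\end{lemma}
\begin{proof}
Choose $P^-$ over $B_h$. A vector bundle over $B_h$ is a direct summand of a trivial one. So there are $B_h$-morphisms from affine spaces to $U_P$ and to $U_{P^-}$ that are surjective on points with values in any $B_h$-algebra. Write $Q=gP$ with $g\in E_P(B'_h)$. Multiplying copies of these two morphisms in independent variables, we get a morphism
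\[
w\colon\AffSp^n_{B_h}\to G_{B_h}
\quad\text{with}\quad w(B_h^n)\subset E_P(B_h)
\]
and a point $x\in(B'_h)^n$ such that $g=w(x)$.

Let $\xi=(\xi_1,\dots,\xi_n)$ be variables, and put
\[
\varphi(\xi)=w(x)\,w(x-\xi)^{-1}\in G(B'_h[\xi]).
\]
Since $\varphi(0)=1$ and $G$ is affine, the pair $(1,\varphi)$ is a point of $G$ over the ring $B'\times_{B'_h}B'_h[\xi]$. This ring is the direct limit of copies of $B'[\xi]$ along the maps $\xi\mapsto h\xi$. As $G$ is finitely presented, $\varphi(h^N\xi)$ comes from $G(B'[\xi])$ for some $N$.

The map $B\to B'$ is surjective modulo every power of $h$. Hence we can write $x=y+h^Nz$, where $y$ comes from $B_h^n$ and $z$ comes from $(B')^n$. Then $g=\varphi(h^Nz)\,w(y)$ is the product of the images of some $g_1\in G(B')$ and $g_2\in E_P(B_h)$. The points $g_1^{-1}Q\in Y(B')$ and $g_2P\in Y(B_h)$ agree over $B'_h$.

Embed $Y$ in a projective space and view these two points as invertible quotients of a free module. By formal gluing of modules \cite[Tag 05ES]{Stacks}, they come from a single invertible quotient over $B$. It defines a point $P'\in Y(B)$, because $B\to B'\times B_h$ is faithfully flat.
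\end{proof}

The following proposition is the heart of the paper. We have a point $P$ away from a divisor $f=0$ and another point on that divisor. We build a finite cover with one sheet that is isomorphic to the base along the divisor, while all the other sheets factor through the given \'etale algebras. On those other sheets the two points are equivalent. The locus where they fail to be equivalent then embeds in the base, and we can patch along it. Patching along a divisor that embeds in the base goes back to Lindel \cite{Lin}.

\begin{proposition}\label{two-covers}
Assume that $Y$ has a point over the residue field of every prime ideal of $A$. Let $F_1,F_2\in A[t]$ be monic polynomials such that
\[
\deg F_1=\deg F_2+1\geqslant2\qquad\text{and}\qquad F_2(0)\in A^\times.
\]
Suppose that the algebras $B_i=A[t]/(F_i)$ are \'etale over $A$ and that $Y(B_i)\neq\varnothing$ for $i=1,2$. Then $Y(A)\neq\varnothing$.
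\end{proposition}
\begin{proof}
The assumptions pass to quotients of $A$. By noetherian induction we may suppose that $Y(A/f)\neq\varnothing$ for all nonzero $f\in A$. If $A$ is artinian, the claim follows from the smoothness of $Y$. Otherwise $A$ has a minimal prime $\pp$ that is not maximal.

Fix $P_i\in Y(B_i)$. By smoothness, $Y$ has a point $P$ over the artinian ring $A_\pp$. It is equivalent to $P_i$ over the artinian ring $B_i\otimes_AA_\pp$. Hence there is $f\notin\pp$ such that $P$ is defined over $A_f$ and
\begin{equation}\label{generic-equivalence}
P\sim P_i\quad\text{over }(B_i)_f,\qquad i=1,2.
\end{equation}
The Jacobson radical of $A$ is not contained in $\pp$, so we may take $f$ in this radical.

\emph{Step 1: the cover.} Since $f\neq0$, we have $Y(A/f)\neq\varnothing$. Let $C$ be given by Lemma~\ref{multisection}, so that $C/f=A/f\times C'$. The polynomials $tF_2$ and $F_1$ are monic of the same degree. So there is a monic $F\in C[t]$ whose reduction modulo $f$ is
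\[
(tF_2,\,F_1)\in(A/f)[t]\times C'[t].
\]
Put $\Gamma=C[t]/(F)$. This is a finite flat $A$-algebra, and there is a point $Q\in Y(\Gamma)$ coming from $C$. Since $F_2(0)$ is a unit,
\begin{equation}\label{decomposition}
\Gamma/f=A/f\ \times\ B_2/f\ \times\ (C'\otimes_AB_1).
\end{equation}
Every maximal ideal of $\Gamma$ contains $f$. Call it \emph{marked} if it belongs to the first factor of \eqref{decomposition}. Let $\Gamma'$ and $\Gamma''$ be the semilocalizations of $\Gamma$ at the marked and at the unmarked maximal ideals, respectively.

Hats will denote $f$-adic completions. The decomposition \eqref{decomposition} lifts to
\[
\widehat\Gamma=\widehat A\times D_2\times D_1.
\]
Here the first factor is $\widehat A$ because it is finite flat over $\widehat A$ with reduction $A/f$. The completion of $\Gamma'$ is $\widehat A$, and the completion of $\Gamma''$ is $D=D_2\times D_1$. Since $B_i$ is \'etale over $A$, the homomorphism $B_i\to D_i/f$ lifts to an $A$-homomorphism $B_i\to D_i$.

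\emph{Step 2: the unmarked sheets.} The points $P_2$ and $P_1$ define a point of $Y(D)$. By \eqref{generic-equivalence}, it is equivalent to $P$ over $D_f$. Apply Lemma~\ref{patching} to $\Gamma''\to D$ and the element $f$. We get $P'\in Y(\Gamma'')$ with $P'\sim P$ over $\Gamma''_f$. Since $\Gamma''$ is semilocal, $P'\sim Q$ over $\Gamma''$. Thus $P\sim Q$ over $\Gamma''_f$. Consequently there is $b\in\Gamma$, lying in no unmarked maximal ideal, such that
\begin{equation}\label{cover-equivalence}
P\sim Q\quad\text{over }\Gamma_{fb}.
\end{equation}

\emph{Step 3: the marked sheet.} Put $h=f\cdot\mathrm N_{\Gamma/A}(b)\in A$. The image of $b$ in $D$ is a unit. So in $\widehat A$ the norm $\mathrm N_{\Gamma/A}(b)$ is a unit multiple of the first component of $b$. Since $\Gamma'\to\widehat A$ is faithfully flat, it follows that
\begin{equation}\label{ideals}
h\Gamma'=fb\,\Gamma'.
\end{equation}

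We claim that $A/h\to\Gamma'/h$ is an isomorphism. All maximal ideals of $\Gamma$ that contain $b$ are marked, so $\Gamma'/b=\Gamma/b$ is a finite $A$-module. Also $\Gamma'/f=A/f$. By \eqref{ideals}, there is an exact sequence
\[
\Gamma'/b\xrightarrow{\ f\ }\Gamma'/h\longrightarrow\Gamma'/f\longrightarrow0,
\]
so $\Gamma'/h$ is a finite $A$-module too. The $f$-adic completion of the map $A/h\to\Gamma'/h$ is the identity of $\widehat A/h$. The claim follows, because $\widehat A$ is faithfully flat over $A$.

The algebra $\Gamma'$ is flat over $A$, and $P$ is defined over $A_h$. By \eqref{cover-equivalence} and \eqref{ideals}, we have $P\sim Q$ over $\Gamma'_h=\Gamma'_{fb}$. Lemma~\ref{patching}, applied to $A\to\Gamma'$ and the element $h$, gives a point of $Y(A)$.
\end{proof}

We can now prove a slightly stronger form of Theorem~\ref{springer}.

\begin{theorem}\label{springer-index}
Assume that $Y$ has a point over the residue field of every prime ideal of $A$ and that $I(Y/A)=\ZZ$. Then $Y(A)\neq\varnothing$.
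\end{theorem}
\begin{proof}
The assumption on residue fields holds for every ring $A(T)$ as well. Take products of the algebras in Definition~\ref{index}. For some nonempty $T$ and some $m\geqslant1$, this gives finite \'etale $A(T)$-algebras of ranks $m+1$ and $m$ over which $Y$ has points. The maximal ideals of $A(T)$ have infinite residue fields, so each of the two algebras is generated by a single invertible element. Proposition~\ref{two-covers} yields $Y(A(T))\neq\varnothing$.

We remove the variables one at a time, so let $T$ be a single variable. Then $Y$ has a point over $A[T,1/u]$ for a polynomial $u$ that is nonzero modulo every maximal ideal of $A$. Let $e>\deg u+1$. Over each residue field $A/\mm$ there is a monic separable polynomial of degree $e$ that is prime to $Tu$. If the field is infinite, take a product of suitable linear factors. If it is finite, take an irreducible polynomial. Lift these polynomials to a monic $F\in A[T]$. The algebra $A[T]/(F)$ is \'etale, and $T$ and $u$ are invertible in it. In particular, $Y$ has a point over it. Doing this for two consecutive values of $e$ and applying Proposition~\ref{two-covers} once more, we get $Y(A)\neq\varnothing$.
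\end{proof}

\section{Geometric lemma}

The following statement is the version for arbitrary degrees of \cite[Lemma~2.1]{Tur}, and we prove it by the same construction. A morphism is \emph{lci of virtual relative dimension zero} if it factors locally as a regular immersion of some codimension $c$ followed by a smooth morphism of relative dimension $c$. No flatness is required.

\begin{lemma}\label{geom-lemma}
Let $A$ be a noetherian semilocal domain, and let $Y$ be a smooth projective $A$-scheme of constant relative dimension. Let $X$ be a projective $A$-scheme, lci of virtual relative dimension zero, with an $A$-morphism $X\to Y$. If the generic fiber of $X$ is finite of degree $m$, then $m\in I(Y/A)$.
\end{lemma}
\begin{proof}
We may assume that $X$ is nonempty. Let $\delta\geqslant0$ be the largest dimension of a closed fiber of $X$. We argue by induction on $\delta$, for all $A$ at once.

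Choose a closed immersion $X\subset W=Y\times\ProjSp^N$ over $Y$, with $N\geqslant1$, and let $c$ be the relative dimension of $W$. This immersion is regular of codimension $c$. Let $\widetilde W$ be the blowup of $W$ along $X$. Its exceptional divisor $E$ is a $\ProjSp^{c-1}$-bundle over $X$. Locally over $W$, the scheme $\widetilde W$ is regularly immersed with codimension $c-1$ in $W\times\ProjSp^{c-1}$. So $\widetilde W\to W$ is lci of virtual relative dimension zero.

Choose a line bundle $L$ on $W$ such that $L(-E)$ is very ample on $\widetilde W$. Let $X'\subset\widetilde W_{A(T)}$ be the generic section of codimension $c$ for this embedding. It maps to $Y$. By Construction~\ref{generic-section}(1), it is lci of virtual relative dimension zero over $A(T)$.

The generic fiber of $\widetilde W$ has dimension $c$, so the generic fiber of $X'$ is finite. On the generic fiber, $L$ is trivial along $E$, and $\OO(-E)$ restricts to $\OO(1)$ on $E$. Therefore the generic fiber of $X'$ has degree
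\[
m'=\bigl(L(-E)^c\bigr)=(L^c)-m.
\]
By Lemma~\ref{intersection}, we have $(L^c)\in I(Y/A)$. It remains to show that $m'$ lies in $I(Y_{A(T)}/A(T))=I(Y/A)$.

The closed fibers of $E$ have dimension at most $\delta+c-1$. The scheme $\widetilde W-E=W-X$ is smooth of relative dimension $c$. If $\delta\geqslant1$, then by Construction~\ref{generic-section}(2) the closed fibers of $X'$ have dimension at most $\delta-1$, and the induction hypothesis applies. If $\delta=0$, then the closed fibers of $X'$ do not meet $E$. In this case $X'$ is finite \'etale of rank $m'$ by Construction~\ref{generic-section}(3).
\end{proof}

Lemma~\ref{geom-lemma} applies whenever $A=\OO$ and $X$ is a regular integral projective $\OO$-scheme whose generic fiber is finite and nonempty. Indeed, a closed immersion $X\subset\ProjSp^N_\OO$ is then regular, and its codimension is $N$, as one sees on the generic fiber.

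\begin{corollary}\label{invertible-primes}
Let $\OO$ be essentially of finite type over $\ZZ$, and let $Y$ be a flag scheme over $\OO$ with $Y(K)\neq\varnothing$. If a prime $\ell$ is invertible in $\OO$, then $I(Y/\OO)\not\subset\ell\ZZ$.
\end{corollary}
\begin{proof}
We use Gabber's theorem: an integral separated scheme of finite type over $\ZZ[1/\ell]$ has a projective alteration of degree prime to $\ell$ with regular source. See \cite[Theorems~2.1 and 2.4]{IT} or \cite[Theorem~1.2.5]{Tem}.

Let $Z\subset Y$ be the reduced closure of a $K$-point. It is a localization of an integral projective scheme over a finitely generated $\ZZ[1/\ell]$-algebra. Apply the theorem to that scheme and localize. We get a regular integral projective $\OO$-scheme that maps to $Y$ and whose generic fiber is finite of degree prime to $\ell$. Now use Lemma~\ref{geom-lemma}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{dim-three}}

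To reach rings essentially of finite type over $\ZZ$, we use three approximation results.
\begin{enumerate}
\item[(a)] A regular ring of prime characteristic $p$ is a filtered direct limit of smooth $\mathbb F_p$-algebras \cite{Pop86}.
\item[(b)] A regular local ring is a filtered direct limit of regular local rings essentially of finite type over $\ZZ$ \cite{Pop19}.
\item[(c)] Let $\OO$ be of characteristic zero with $2\in\OO^\times$, and let $0\neq a\in\OO$ lie in exactly one maximal ideal. Let $R$ be a finitely presented $\ZZ[1/2][T]$-algebra such that $R[1/T]$ is smooth over $\ZZ[1/2][T^{\pm1}]$. Then every homomorphism $R\to\OO$ with $T\mapsto a$ factors through a semilocal regular domain essentially of finite type over $\ZZ[1/2]$ \cite[Lemma~5.3]{Tur}.
\end{enumerate}
Statement (c) is not needed when $\OO$ is local.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{simple-reduction}, we may assume that $G$ is absolutely simple and adjoint. By Lemma~\ref{type-A}, we may assume that it is not of inner type $A_n$. Then $2\in\Sigma(G)$, so $2\in\OO^\times$. Let $Y$ be a flag scheme of $G$ with $Y(K)\neq\varnothing$. We prove that $Y(\OO)\neq\varnothing$ by induction on the number $s$ of maximal ideals of $\OO$.

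It suffices to find a \emph{model} of $Y$. By this we mean a homomorphism $\OO_0\to\OO$ from a semilocal regular domain essentially of finite type over $\ZZ$, together with a flag scheme $Y_0$ over $\OO_0$ that has a point over the fraction field of $\OO_0$ and pulls back to $Y$. Indeed, suppose that a model is given. After localizing $\OO_0$, we may assume that the primes of $\Sigma(G)$ are invertible in it. By Corollary~\ref{invertible-primes} and \eqref{base-change}, no prime of $\Sigma(G)$ divides all elements of $I(Y/\OO)$. By Lemma~\ref{torsion-primes}, no other prime does either. Hence $I(Y/\OO)=\ZZ$. Lemma~\ref{residue-points} and Theorem~\ref{springer-index} then give $Y(\OO)\neq\varnothing$.

Suppose first that $s=1$ or that $\OO$ has positive characteristic. Choose $a\neq0$ with $Y(\OO[1/a])\neq\varnothing$. The group $G$, the type, the element $a$ and this point all descend to some regular ring in the direct system given by (a) or (b). Semilocalize that ring at the preimages of the maximal ideals of $\OO$. The result is a domain, since $\spec\OO$ maps to a single connected component. The descended element is nonzero because $a$ is. So we obtain a model.

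Now suppose that $s\geqslant2$ and that $\OO$ has characteristic zero. Let $\mm_1,\dots,\mm_s$ be the maximal ideals. By induction, $Y$ has a point over the semilocalization at $\mm_1,\dots,\mm_{s-1}$. So there is a point $P\in Y(\OO[1/a])$ with $a\notin\mm_1\cup\dots\cup\mm_{s-1}$. If $a$ is a unit, we are done. Otherwise $a$ is nonzero and lies in exactly one maximal ideal.

Let $G_0$ be the split form of $G$ over $\ZZ[1/2]$, and embed $\Aut(G_0)$ in some $\GL_N$. The quotient $M=\GL_N/\Aut(G_0)$ is smooth and affine \cite[Corollaire~6.12]{CTS79}, and it carries a tautological form $\mathcal G$ of $G_0$. Every $\GL_N$-torsor over $\OO$ is trivial, so $G$ is the pullback of $\mathcal G$ along an $\OO$-point of $M$. Let $J\to M$ be the scheme of pairs of opposite parabolic subgroups of $\mathcal G$. \'Etale locally on $M$, it is a finite disjoint union of quotients of $\mathcal G$ by Levi subgroups. So $J$ is smooth and affine. Write $M=\spec R_M$ and $J=\spec R_J$.

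The subgroup $P$ and an opposite subgroup define a homomorphism $R_J\to\OO[1/a]$ extending $R_M\to\OO$. Choose generators $x_1,\dots,x_n$ of the $R_M$-algebra $R_J$. Choose $\nu$ so that multiplication by $a^\nu$ takes all their images into $\OO$. Put
\[
R=R_M[T,\,T^\nu x_1,\dots,T^\nu x_n]\subset R_J[T^{\pm1}].
\]
Then $R[1/T]=R_J[T^{\pm1}]$ is smooth over $\ZZ[1/2][T^{\pm1}]$, and $T\mapsto a$ defines a homomorphism $R\to\OO$. By (c), this homomorphism factors through a semilocal regular domain $\OO_0$ essentially of finite type over $\ZZ$.

The image of $T$ in $\OO_0$ is nonzero, and $\mathcal G$ has a parabolic subgroup over $\OO_0[1/T]$ that pulls back to $P$. Its type extends to $\OO_0$ by normality. Let $Y_0$ be the flag scheme of this type. Its pullback to $\OO$ is $Y$, because the two types agree over $\OO[1/a]$. Thus $Y_0$ is a model.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dim-three}]
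Let $Y$ be a flag scheme with a $K$-point. Embed $Y$ in a projective space, and choose homogeneous coordinates of the point that lie in $\OO$. On an excellent regular scheme of dimension at most three, a nonzero ideal becomes invertible after finitely many blowups with regular centers \cite[\S 4]{CP}. Apply this to the ideal generated by the coordinates. We get a projective birational morphism $X\to\spec\OO$, with $X$ regular, together with an $\OO$-morphism $X\to Y$. Lemma~\ref{geom-lemma} gives $I(Y/\OO)=\ZZ$. We conclude by Lemma~\ref{residue-points} and Theorem~\ref{springer-index}.
\end{proof}

\begin{remark}\label{remaining}
The invertibility of the primes in $\Sigma(G)$ enters only through Corollary~\ref{invertible-primes} and statement (c). Suppose that, for each $\ell\in\{2,3,5\}$, every integral separated scheme of finite type over $\ZZ$ has a projective alteration of degree prime to $\ell$ whose source is integral and a local complete intersection. Such a source embeds regularly in any regular scheme containing it as a closed subscheme, so Lemma~\ref{geom-lemma} still applies. Corollary~\ref{invertible-primes} then holds for these $\ell$ with no invertibility assumption. Hence Conjecture~\ref{conj} holds for all reductive groups over every $\OO$ that is essentially of finite type over $\ZZ$, and then, by (b), over every regular local ring. In particular, the conjecture for local rings follows from projective resolution of singularities.
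\end{remark}

\end{document}
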